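\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon}
\newcommand{\smin}{\smallsetminus}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
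\newcommand{\emb}{\textup{emb}}
\newcommand{\hol}{\textup{hol}}
\newcommand{\nr}{\textup{nr}}
\newcommand{\ev}{\textup{ev}}
\newcommand{\pr}{\textup{pr}}

\begin{document}

\title[The Hilbert scheme of smooth curves]{The discriminant method and the Hilbert scheme of smooth curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $n\ge 3$ we determine the stable integral homology of the Hilbert scheme of smooth
curves of degree $d$ and genus $g$ in $\PP^n$. In a range which grows linearly with $g$ and $d-2g$,
it is the homology of a space of sections of a bundle of Thom spaces on $\PP^n$. The stable Betti
numbers grow exponentially, in odd as well as in even degrees. The main step is an analogue for
holomorphic embeddings of Segal's theorem on holomorphic maps. We prove it for projective manifolds
of any dimension, using the multilocal discriminant method of Reis and Weiss.
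\end{abstract}
\maketitle

\section{Introduction} \label{sec-intro}
Vassiliev's discriminant method \cite{Vas} compares spaces of maps by examining the maps which have
been excluded. In its usual form it requires that the faults of a map can be detected one point at a
time. Reis and Weiss \cite{RW} lifted this restriction for smooth maps to euclidean space, by
recognizing the filtration of the resolved discriminant as a Taylor tower in the sense of manifold
calculus \cite{Wei}. Here we apply their idea to a problem in algebraic geometry: to find the stable
homology of the space of smooth curves in a fixed projective space, such as $\PP^3$. This is the
analogue for embedded curves of the problem which Madsen and Weiss \cite{MW} solved for abstract curves.

We begin with the known answer for smooth surfaces. Fix $n\ge 3$ and let $\sE_{d,g}$ be the space of
closed connected oriented smooth surfaces of degree $d$ and genus $g$ in $\PP^n=\CC P^n$, with the
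$C^\infty$ topology. It is path connected by general position. For a complex vector space $V$, let
$\sS(V)$ be the one-point compactification of the space of oriented real affine $2$-planes in $V$.
A surface $\Sigma\in\sE_{d,g}$ determines a section of the bundle $\sS(T\PP^n)\to\PP^n$ by
\emph{scanning}: the value at $x$ is the affine plane which approximates $\Sigma$ near $x$, or $\infty$
if $x$ is far from $\Sigma$. (A formula is given in section~\ref{sec-scan}.) Let $\Gamma_{d,g}$ be the
path component of the space of continuous sections which contains the image of $\sE_{d,g}$.

\begin{thm} \label{thm-crw} \cite{CRW}
The scanning map $\sE_{d,g}\to\Gamma_{d,g}$ induces an isomorphism in integral homology in degrees
$\le (2g-2)/3$.
\end{thm}

Now let $\sH_{d,g}\subset\sE_{d,g}$ be the Hilbert scheme of smooth connected complex curves of degree
$d$ and genus $g$ in $\PP^n$, with the analytic topology. Let $\sS^\CC(V)\subset\sS(V)$ consist of
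$\infty$ and the complex affine lines, with their complex orientation. This is the Thom space of the
tautological quotient bundle on $\PP(V)$. The elements of $\Gamma_{d,g}$ with values in
$\sS^\CC(T\PP^n)$ form a single path component $\Gamma^\CC_{d,g}$ of the section space of that bundle
(lemma~\ref{lem-complex}).

We call a map \emph{homologically $r$-connected} if it is bijective on integral homology in degrees
$<r$ and surjective in degree $r$. Put
\[ r_1=(2n-5)\Big\lfloor\frac{d-2g+1}{8}\Big\rfloor-2~,\qquad
   r_2=\Big\lfloor\frac{2g-2}{3}\Big\rfloor~. \]

\begin{thm} \label{thm-main}
For $n\ge 3$, the scanning map $\sH_{d,g}\to\Gamma^\CC_{d,g}$ is homologically
$\min(r_1,r_2)$-connected.
\end{thm}

The target has an algebraic model which depends polynomially on $d$ and $g$. This gives the following.
Let $\rho$ be the smallest modulus of a root of
\[ P(t)=1+t^{n-1}+t^n+\dots+t^{2n-2}~. \]

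\begin{cor} \label{cor-betti}
For $n\ge3$ there are integers $\beta_i=\beta_i(n)$ such that $\dim H^i(\sH_{d,g};\QQ)=\beta_i$
whenever $g\ge g_0(i,n)$ and $d\ge d_0(g,i,n)$. They satisfy
\[ \limsup_{i\textup{ even}}\beta_i^{1/i}\ge\rho^{-1/2}>1~,\qquad
   \limsup_{i\textup{ odd}}\beta_i^{1/i}\ge\rho^{-1/2}>1~. \]
\end{cor}

By contrast, the stable rational cohomology of the moduli space of curves, and that of the moduli space
of surfaces with a continuous map to $\PP^n$, is a polynomial ring on tautological classes
\cite{MW,CM}. It is concentrated in even degrees and has subexponential growth.

\medskip
We now explain how theorem~\ref{thm-main} splits into two statements. A \emph{negative line} is a
complex line with the opposite of its complex orientation. Let $\sE^\nr_{d,g}\subset\sE_{d,g}$ be the
open set of \emph{nonreversing} surfaces, those for which no tangent plane is a negative line. It
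contains $\sH_{d,g}$. Let $\Gamma^\nr_{d,g}\subset\Gamma_{d,g}$ consist of the sections which never
take as a value a negative line through the origin. We shall see that the inclusion
$\Gamma^\CC_{d,g}\to\Gamma^\nr_{d,g}$ is a weak equivalence. Therefore theorem~\ref{thm-main} follows
from the next two theorems.

\begin{thm} \label{thm-hilb}
For $n\ge3$ and all $g\ge0$, the inclusion $\sH_{d,g}\to\sE^\nr_{d,g}$ is homologically $r_1$-connected.
\end{thm}

\begin{thm} \label{thm-scan}
For $n\ge3$, the scanning map $\sE^\nr_{d,g}\to\Gamma^\nr_{d,g}$ is homologically $r_2$-connected.
\end{thm}

Theorem~\ref{thm-hilb} has a counterpart in all dimensions. If $X$ is a projective manifold of complex
dimension $m$ and $n\ge 2m+1$, then the space of holomorphic embeddings $X\to\PP^n$ of a given degree
has the homology of a space of smooth embeddings, in a range which grows with the ampleness of the
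degree. This is theorem~\ref{thm-emb}.

\medskip
All three comparisons come from one principle, theorem~\ref{thm-compare}. From \cite{RW} we take the
notion of a coherently open multilocal condition, the use of total homotopy fibers over configuration
spaces as layers, and the proof of convergence by duality, in which the codimension of a bad event must
outweigh its complexity. The theorems of \cite{RW} do not apply directly. Holomorphic sections do not
give an isotopy invariant functor on open sets, and they cannot be perturbed so that each has only
finitely many bad points: think of multiple covers. We therefore use a model for the Taylor
approximations which needs neither property. For theorem~\ref{thm-hilb} the calculus takes place on the
curve. For theorem~\ref{thm-scan} it takes place on $\PP^n$, and the layers are compared by means of
the relative form of theorem~\ref{thm-crw}.

\medskip
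Segal \cite{Seg} proved that holomorphic maps from a curve to $\PP^n$ approximate continuous maps in
homology. Mostovoy \cite{Mos} and Aumonier \cite{AuMaps} extended this to sources of higher dimension
by the discriminant method; see also \cite{Tom,AuH,DT}. The conditions imposed on the maps in these
papers are local. Moduli spaces of holomorphic maps from a varying curve were considered by Ayala
\cite{Aya}, who reports an error in his argument. The maps from a curve which are not embeddings have
complex codimension $n-2$. So results about maps describe $\sH_{d,g}$ only in degrees below about
$2n-5$, and for $n=3$ not even $H_1$ is covered. To our knowledge, calculations in a range of that
kind, bounded in terms of $n$, are due to Aumonier. Picard groups of Hilbert schemes of smooth curves
were calculated by Kouvidakis \cite{Kou}. We know of no earlier description of $H_*(\sH_{d,g})$ in an
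unbounded range for any fixed $n\ge 3$.

The closest relative of theorem~\ref{thm-main} is Aumonier's scanning theorem for smooth
\emph{hypersurfaces} \cite{AuScan}, which includes the case $n=2$. It rests on the fact that a
hypersurface has a single equation. Aumonier \cite{AuGood} has also used Goodwillie calculus to reduce a
scanning theorem with extra structure to one with marked points, and section~\ref{sec-scan} is similar
in spirit. Tosteson \cite{Tos} combines an algebraic-to-topological comparison with a theorem of
Madsen-Weiss type, for strata of abelian differentials. We have not tried to optimize $r_1$, and we say
nothing about $d<2g$.

\section{The discriminant method as a comparison principle} \label{sec-compare}
Let $M$ be a closed smooth manifold of dimension $\ell$. We write $\binom{M}{p}$ for the space of
$p$-element subsets of $M$, and $C_*$ for singular chains. Dimension means Hausdorff dimension, and a
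set of negative dimension is empty. Our conventions on sheaves are in appendix~\ref{sec-sheaves}.

\begin{defn} \label{defn-cond} {\rm
A \emph{condition over $M$} on a space $\sX$ assigns to each $s\in\sX$ a subset of $M$, whose elements
are called \emph{singular} for $s$, and an equivalence relation on the set of nonsingular points.
A subset $K\subset M$ is \emph{admissible} for $s$ if it contains no singular point and no two distinct
equivalent points. Let
\[ \sX_K=\{s\in\sX~|~K\textup{ is admissible for }s\}~. \]
We require the condition to be \emph{coherently open}: if $K$ is compact and $s\in\sX_K$, then $K$ has
a neighborhood $K'$ such that $\sX_{K'}$ is a neighborhood of $s$. The \emph{defect}
$e(s)\in\{0,1,\dots,\infty\}$ is the least number of points which must be deleted from $M$ in order to
leave an admissible set.
}
\end{defn}

Thus $\sX_K$ is open for compact $K$, and $\sX_M=\{s~|~e(s)=0\}$. Conditions can be pulled back along
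continuous maps.

\begin{defn} \label{defn-large} {\rm
A condition on $\sX$ is \emph{$(c,q)$-large} if $\sX$ is covered by open sets $O$ of the following kind.
The set $O$ is identified with an open subset of a Fr\'echet space (possibly of finite dimension), and
that space has a directed family of finite dimensional linear subspaces $A$, with dense union, such that
\begin{equation} \label{eqn-large}
\dim\{s\in O\cap A~|~e(s)\ge j\}~\le~\dim A-cj \qquad\textup{for }1\le j\le q~.
\end{equation}
We also call the condition $(c,q)$-large if its pullback along some retraction $\sX'\to\sX$ has this
property.
}
\end{defn}

For finite $T\subset M$ let $D_T\sX$ be the total homotopy fiber of the cube $S\mapsto C_*(\sX_S)$,
where $S\subset T$. Explicitly, it is the total complex of
\[ C_*(\sX_T)\lra\bigoplus_{|T\smin S|=1}C_*(\sX_S)\lra\cdots\lra C_*(\sX_\emptyset)~, \]
with $C_i(\sX_S)$ placed in degree $i-|T\smin S|$. In particular $D_\emptyset\sX=C_*(\sX)$.

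\begin{thm} \label{thm-compare}
Let $c\ge2$, $h\ge1$ and $r\le(c-1)h-2$ be integers, and put $q=(\ell+2)h$. Let $\sX\to\sY$ be a
continuous map. Suppose that $\sY$ carries a condition over $M$, that $\sX$ carries its pullback, and
that both are $(c,q)$-large. If
\[ D_T\sX\lra D_T\sY \]
is homologically $(r+\ell|T|)$-connected for all $T\subset M$ with $0\le|T|\le 2h-2$, then
$\sX_M\to\sY_M$ is homologically $r$-connected.
\end{thm}

For the proof put $k=2h-2$. Let $Q_k$ be the set of functions $w\co M\to[0,1]$ which are nonzero at no
more than $k$ points. We give it the Hausdorff metric on the sets $\{(x,t)~|~0\le t\le w(x)\}$.
The map $(M\times[0,1])^k\to Q_k$ which takes $(x_i,t_i)_i$ to $\max_i t_i1_{x_i}$ is Lipschitz and
onto. Hence $Q_k$ is compact, of dimension $\le(\ell+1)k$, and has the quotient topology. It is
contractible by scaling. It is filtered by the closed subspaces $Q_p$, and passing to the support
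defines a fiber bundle
\begin{equation} \label{eqn-support}
Q_p\smin Q_{p-1}\lra\binom{M}{p}
\end{equation}
whose fiber over $T$ is $(0,1]^T$. Write $\tau(w)=w^{-1}(1)$ and
\[ \sU=\{(s,w)\in\sX\times Q_k~|~\tau(w)\textup{ is admissible for }s\}~. \]
The set $\{(x,w)~|~w(x)=1\}$ is closed in $M\times Q_k$. So $\{w~|~\tau(w)\subset K'\}$ is open for
every open $K'\subset M$, and coherent openness implies that $\sU$ is open.

Let $\sC_\sU$ be the complex of sheaves on $Q_k$ which is associated with $\sU$ in
appendix~\ref{sec-sheaves}. It is the subcomplex of the constant complex $C_*(\sX)$ whose stalk at $w$
is $C_*(\sX_{\tau(w)})$. Our substitute for the $k$-th Taylor approximation is
\[ T_k\sX=R\Gamma(Q_k;\sC_\sU)~, \]
graded homologically. Since $\sC_\sU$ contains the constant complex $C_*(\sX_M)$ and $Q_k$ is compact
and contractible, we have a natural map
\begin{equation} \label{eqn-taylor}
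C_*(\sX_M)~\simeq~R\Gamma(Q_k;C_*(\sX_M))\lra T_k\sX~.
\end{equation}

\begin{lem} \label{lem-layers}
Under the hypotheses of theorem~\ref{thm-compare}, the map $T_k\sX\to T_k\sY$ is homologically
$r$-connected.
\end{lem}

\proof Let $\mathcal K$ be the mapping cone of the map between the two complexes of sheaves on $Q_k$.
The fiber $(0,1]^T$ of~(\ref{eqn-support}) is the union of the open faces $\{w~|~\tau(w)=S\}$, of
dimension $|T\smin S|$, for $S\subset T$. The complex $\mathcal K$ is constant on each face. Its
compactly supported cohomology on $(0,1]^T$ is therefore computed by cellular cochains, and these form
the mapping cone of $D_T\sX\to D_T\sY$. By hypothesis the cohomology is concentrated in cohomological
degrees $<-r-\ell p$, where $p=|T|$. The base of~(\ref{eqn-support}) has dimension $\ell p$. So the
Leray spectral sequence shows that $R\Gamma_c(Q_p\smin Q_{p-1};\mathcal K)$ is concentrated in degrees
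$<-r$. By induction on $p$ the same holds for $R\Gamma(Q_p;\mathcal K)$, for $p\le k$. \qed

\medskip
To study~(\ref{eqn-taylor}) we look at the slices of $\sU$ in the other direction,
\[ F_s=\{w\in Q_k~|~\tau(w)\textup{ is admissible for }s\}~. \]

\begin{lem} \label{lem-slices}
Suppose that $0<e(s)<\infty$. Then $H^b_c(F_s)=0$ for $b>\min(e(s),k)$. If $e(s)<h$, then
$H^b_c(F_s)=0$ for all $b$.
\end{lem}

\proof Let $Z\subset M$ consist of the points which are singular for $s$ or equivalent to some other
point. A singular point contributes $1$ to $e(s)$, and an equivalence class of size $u$ contributes
$u-1$. Hence $|Z|\le 2e(s)$. Let $Q'\subset Q_k$ be the closed set of functions supported in $Z$.
If $T$ contains a point outside $Z$, then the corresponding coordinate has no influence on
admissibility. In that case $F_s\cap(0,1]^T$ has a direct factor $(0,1]$, and its compactly supported
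cohomology is zero. Using~(\ref{eqn-support}) and the Leray spectral sequence we obtain
$H^*_c(F_s\smin Q')=0$, so that
\[ H^*_c(F_s)\cong H^*_c(F_s\cap Q')~. \]

Filter $F_s\cap Q'$ by the size of the support. The differences are finite disjoint unions of the
spaces $F_s\cap(0,1]^T$, where $T\subset Z$ and $|T|\le k$. Such a space is a product. It has a factor
$(0,1)$ for each singular point in $T$. For each equivalence class meeting $T$ in $u\ge1$ points, it
has a factor consisting of the points of $(0,1]^u$ with at most one coordinate equal to $1$. The
cellular cochain complex with compact supports of this factor is a surjection $\ZZ^u\to\ZZ$, in degrees
$u-1$ and $u$. By the K\"unneth theorem, $H^*_c(F_s\cap(0,1]^T)$ is concentrated in a single degree,
namely $|T|$ minus the number of classes meeting $T$. That degree is at most $\min(e(s),k)$. This
proves the first statement.

If $e(s)<h$, then $|Z|\le k$ and $Q'=[0,1]^Z$. Since $e(s)>0$, the set $Z$ is not admissible, so the
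closed set $Q'\smin F_s$ contains $(1,\dots,1)$. It is star-shaped about that point, because $\tau(w)$
can only grow as $w$ moves towards it. Therefore
$H^*_c(F_s\cap Q')=H^*(Q',Q'\smin F_s)=0$. \qed

\begin{prop}[Convergence] \label{prop-conv}
If the condition on $\sX$ is $(c,q)$-large, then the mapping cone $E(\sX)$ of~{\rm(\ref{eqn-taylor})}
has $H_iE(\sX)=0$ for $i<(c-1)h$.
\end{prop}

\proof Suppose first that $\sX$ is open in $A=\RR^N$ and satisfies~(\ref{eqn-large}). Let
$B=\sX\smin\sX_M$ be the discriminant and let $\sU_B=\sU\cap(B\times Q_k)$. This is the complement in
$\sU$ of the open set $\sX_M\times Q_k$. By lemma~\ref{lem-dual},
\[ H_iE(\sX)\cong H^{N-i}_c(\sU_B)~. \]
The Leray spectral sequence of $\sU_B\to B$ has terms $H^a_c(B;\sG^b)$, where the stalk of $\sG^b$ at
$s$ is $H^b_c(F_s)$. We show that they vanish unless $a+b\le N-(c-1)h$.

Let $b\le k$ and put $j=\max(b,h)\le q$. By lemma~\ref{lem-slices} the stalks of $\sG^b$ vanish outside
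the set where $e(s)\ge j$. By~(\ref{eqn-large}) and lemma~\ref{lem-supp}, a nonzero term has
\[ a+b\le N-cj+b\le N-(c-1)j\le N-(c-1)h~. \]
Let $b>k$. Then the stalks vanish outside the set where $e(s)=\infty$, which has dimension $\le N-cq$.
They vanish everywhere if $b>(\ell+1)k$. So a nonzero term has
\[ a+b\le N-c(\ell+2)h+2(\ell+1)h\le N-ch~. \]
This settles the finite dimensional case.

Next let $O$ and the subspaces $A$ be as in definition~\ref{defn-large}. For every open $O'\subset O$
the map
\[ \textup{colim}_A\,C_*(O'\cap A)\lra C_*(O') \]
is a quasi-isomorphism. Indeed this is true for convex $O'$ by density, and both sides have the
Mayer-Vietoris property and commute with directed unions. We apply this to $O_M$ and to the sets
$O_{\tau(w)}$. As $R\Gamma(Q_k;-)$ commutes with directed colimits and respects stalkwise
quasi-isomorphisms, we get $H_iE(O)=\textup{colim}_A\,H_iE(O\cap A)$. So the proposition holds for $O$
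and for all its open subsets.

The functor $O\mapsto E(O)$ on open subsets of $\sX$ has the Mayer-Vietoris property and commutes with
directed unions, since this is true on stalks. Hence the proposition holds for finite unions of charts,
by induction, and then for $\sX$. Finally, if $\sX$ is a retract of $\sX'$ as in
definition~\ref{defn-large}, then $E(\sX)$ is a retract of $E(\sX')$. \qed

\proof[Proof of theorem~\ref{thm-compare}] By proposition~\ref{prop-conv}, the maps~(\ref{eqn-taylor})
for $\sX$ and $\sY$ are bijective on homology in degrees $\le(c-1)h-2$, hence in degrees $\le r$.
Now apply lemma~\ref{lem-layers}. \qed

\begin{rem} \label{rem-interpol} {\rm
To verify~(\ref{eqn-large}) we use \emph{interpolating} subspaces. Given a smooth vector bundle on a
closed manifold and an integer $u$, there is a finite dimensional space $A_0$ of smooth sections which
maps onto the space of $1$-jets at any $u$ distinct points. To obtain it, embed the manifold in
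euclidean space and multiply finitely many sections generating the bundle by all polynomials of degree
$\le2u$. As our directed family we can then take all finite dimensional spaces of smooth sections which
contain $A_0$.
}
\end{rem}

\section{Holomorphic embeddings} \label{sec-hol}
Let $m\ge1$ and $n\ge 2m+1$. A real linear map $\lambda\co\CC^m\to\CC^n$ is the sum of a complex linear
map $\lambda'$ and an antilinear map $\lambda''$. We call $\lambda$ \emph{nonreversing} if
$\lambda'+t\lambda''$ is injective for all $t\in[0,1]$. A smooth map between complex manifolds is
nonreversing if its derivative is so at every point.

\begin{lem} \label{lem-linear}
The nonreversing maps form an open semi-algebraic set whose complement has real codimension
$\ge2n-2m$. Scaling $\lambda''$ to zero is a deformation retraction of this set onto the set of
injective complex linear maps. For $m=1$, a map is nonreversing if and only if it is injective and its
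oriented image is not a negative line.
\end{lem}

\proof For fixed $t>0$, the map $\lambda\mapsto\lambda'+t\lambda''$ is a linear automorphism, so
injectivity fails in codimension $2n-2m+1$. For $t=0$ it fails in codimension $2n-2m+2$. Letting $t$
vary costs at most one dimension. Openness and the statement about scaling are clear. For $m=1$ write
$\lambda(z)=za+\bar zb$. The condition fails exactly when $a=\mu b$ with $|\mu|\le1$, that is, when
$\lambda(z)=(\mu z+\bar z)b$. If $|\mu|=1$ or $b=0$ these are the noninjective maps. Otherwise they are
the orientation reversing isomorphisms onto complex lines. \qed

\medskip
Let $X$ be a connected projective manifold of complex dimension $m$. Recall that a holomorphic line
bundle $L$ on $X$ is \emph{$p$-jet ample} if $H^0(X;L)\to\bigoplus_iL/\mathfrak m_{x_i}^{p_i}L$ is onto
whenever the points $x_i$ are distinct and $\sum p_i\le p+1$. Let $\alpha\in H^2(X;\ZZ)$ be the Chern
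class of a holomorphic line bundle. We write
\[ \emb^\hol_\alpha(X,\PP^n)~\subset~\emb^\nr_\alpha(X,\PP^n) \]
for the spaces of holomorphic, respectively smooth nonreversing, embeddings which pull the hyperplane
class back to $\alpha$.

\begin{thm} \label{thm-emb}
Let $n\ge2m+1$. Suppose that $\alpha-c_1(K_X)$ is ample and that all holomorphic line bundles with
Chern class $\alpha$ are $p$-jet ample. Then the inclusion
$\emb^\hol_\alpha(X,\PP^n)\to\emb^\nr_\alpha(X,\PP^n)$ is homologically $r$-connected, where
\begin{equation} \label{eqn-range}
r=(2n-4m-1)\Big\lfloor\frac{p+1}{4m+4}\Big\rfloor-2~.
\end{equation}
\end{thm}

For any $p$, the hypotheses hold once a large multiple of an ample class has been added to $\alpha$
\cite[Prop.~A.7]{AuScan}.

We begin with a single holomorphic line bundle $L$. Let $\VV$ be the space of smooth sections of
$L^{\oplus(n+1)}$ and $V\subset\VV$ the space of holomorphic sections. An element $s\in\VV$ defines a
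map $[s]$ to $\PP^n$ away from its zeros. Call $x\in X$ singular for $s$ if $s(x)=0$, or if the
derivative of $[s]$ at $x$ is not nonreversing. Call two nonsingular points equivalent if they have the
same image under $[s]$. This condition over $X$ is coherently open. Indeed, a map which is injective on
a compact set and immersive at its points is an embedding on a compact neighborhood, and so is every
map which is $C^1$-close to it. The set $\VV_X$ consists of the nowhere vanishing $s$ for which $[s]$ is
a nonreversing embedding.

\begin{prop} \label{prop-fixedL}
If $L$ is $p$-jet ample, then $V_X\to\VV_X$ is homologically $r$-connected, with $r$ as
in~{\rm(\ref{eqn-range})}.
\end{prop}

\proof We apply theorem~\ref{thm-compare} with $\ell=2m$, $c=2n-4m\ge2$ and
$h=\lfloor(p+1)/(4m+4)\rfloor$. We may assume $h\ge1$. Note that $2q\le p+1$.

First we verify~(\ref{eqn-large}), for $A=V$ and for every finite dimensional $A\subset\VV$ which
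interpolates real $1$-jets at $2q$ points. Let $e(s)\ge j$, where $j\le q$. Then we can find $a$
singular points and disjoint sets $T_1,\dots,T_u$ of nonsingular points, on each of which $[s]$ is
constant, such that $|T_i|\ge2$ and
\[ a+\sum_i(|T_i|-1)=j~. \]
Fix the numbers $a$ and $|T_i|$; there are finitely many choices. Since
$2a+\sum|T_i|\le2j\le p+1$, the space $A$ maps onto the product of the $1$-jet spaces at the $a$
points (holomorphic jets if $A=V$) and the fibers of $L^{\oplus(n+1)}$ at the other points. By
lemma~\ref{lem-linear} and its proof, the singular jets form a semi-algebraic set of codimension
$\ge2n-2m$ in either kind of jet space. The requirement that the values on $T_i$ be nonzero and
proportional has codimension $2n(|T_i|-1)$. Therefore the set of pairs consisting of such an $s\in A$
and such a configuration is locally contained in the preimage of a semi-algebraic set under a
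submersion, and its dimension is at most
\[ \dim A-a(2n-4m)-\sum_i\big(2n(|T_i|-1)-2m|T_i|\big)~\le~\dim A-cj~. \]
Here we have used $|T_i|\le2(|T_i|-1)$. Projection to $A$ does not increase the dimension. This
proves~(\ref{eqn-large}).

Now let $S\subset X$ have at most $2h-2$ elements. Choose holomorphic coordinates and a holomorphic
trivialization of $L$ near $S$. Taking $1$-jets at $S$ gives linear surjections from $\VV$ to the space
of real jets, and from $V$ to the subspace of holomorphic jets. The sets $\VV_S$ and $V_S$ are the
preimages of the sets of admissible jets, and are homotopy equivalent to them. Scaling the antilinear
part of the derivative of $s$ scales the antilinear part of the derivative of $[s]$, and does not
change the values. By lemma~\ref{lem-linear} it deforms the admissible real jets onto the admissible
holomorphic jets. So $V_S\to\VV_S$ is a homotopy equivalence. Hence $D_TV\to D_T\VV$ is a
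quasi-isomorphism for $|T|\le2h-2$. \qed

\medskip
To let $L$ and $X$ vary we use the following lemma of Aumonier and Das, in the form stated
in~\cite{AuMaps}.

\begin{lem} \label{lem-micro} \cite[Lemma~3.8]{AD}
Let $U\to\sB$ be the restriction of a fiber bundle projection to an open subset, and let $E\to\sB$ be a
fiber bundle. A map $U\to E$ over $\sB$ which is homologically $r$-connected on each fiber is
homologically $r$-connected.
\end{lem}

\proof[Proof of theorem~\ref{thm-emb}] Fix a smooth complex line bundle $L$ with Chern class $\alpha$.
Let $\sB$ be the space of holomorphic structures $\bar\partial_b$ on $L$. It is an affine space over
the $\bar\partial$-closed $(0,1)$-forms, hence contractible. The spaces $\VV$ and $\VV_X$ do not depend
on $b\in\sB$. The spaces $V_b\subset\VV$ of holomorphic sections have constant dimension, by Kodaira
vanishing and Riemann-Roch. They are the kernels of the continuous family of elliptic operators
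$\bar\partial_b^*\bar\partial_b$, and so they form a vector subbundle of $\sB\times\VV$. The set
\[ U=\{(b,s)~|~s\in V_b\cap\VV_X\} \]
is open in that bundle. By proposition~\ref{prop-fixedL} and lemma~\ref{lem-micro}, the inclusion
$U\to\sB\times\VV_X$ is homologically $r$-connected. Hence so is the projection $U\to\VV_X$.

An element of $\VV_X$ is the same as a nonreversing embedding $f$ together with a smooth isomorphism
$f^*\mathcal O(1)\cong L$. Thus $\VV_X\to\emb^\nr_\alpha(X,\PP^n)$ is a principal bundle with group
$G=C^\infty(X,\CC^*)$. If $[s]$ is holomorphic, there is exactly one $b$ with $s\in V_b$. It depends
continuously on $s$, since each coordinate of $s$ is a holomorphic frame wherever it is nonzero.
Therefore $U\to\VV_X$ identifies $U$ with the part of the principal bundle lying over
$\emb^\hol_\alpha(X,\PP^n)$. The homotopy orbit spectral sequence, with terms
$H_a(BG;H_j(\VV_X,U))$, converges to the homology of the pair of base spaces. As $H_j(\VV_X,U)=0$ for
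$j\le r$, the theorem follows. \qed

\proof[Proof of theorem~\ref{thm-hilb}] We may assume $d\ge2g+7$. Let $X$ be a closed oriented smooth
surface of genus $g$ and $L$ a smooth complex line bundle of degree $d$ on it. We repeat the previous
proof, taking for $\sB$ the space of pairs consisting of a complex structure on $X$, compatible with
the orientation, and a holomorphic structure on $L$. This is a bundle of affine spaces over the
contractible space of almost complex structures, so it is contractible. By the last part of
lemma~\ref{lem-linear}, the set $\VV_X$ is still independent of $b\in\sB$. By Riemann-Roch, $V_b$ has
constant dimension and $L$ is always $(d-2g)$-jet ample. With $m=1$ and $p=d-2g$, the
number~(\ref{eqn-range}) is $r_1$.

So $U\to\VV_X$ is homologically $r_1$-connected. It is a homeomorphism onto the set of those $s$ for
which the oriented image of $[s]$ is a complex curve, because that image determines the complex
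structure on $X$. In other words, $U$ is the preimage of $\sH_{d,g}$ under
\[ \VV_X\lra\emb^\nr_d(X,\PP^n)\lra\sE^\nr_{d,g}~. \]
The second arrow is also a principal bundle \cite{BF}, with the orientation preserving diffeomorphisms
of $X$ as its group. Two applications of the homotopy orbit spectral sequence complete the proof. \qed

\begin{rem} {\rm
We have used that the analytic topology on $\sH_{d,g}$ agrees with the $C^\infty$ topology. For
$d\ge2g-1$ the scheme is smooth, and its map to $\sE_{d,g}$ is continuous by Ehresmann's theorem for
the universal curve. Conversely, suppose that $C_i\to C$ in the $C^\infty$ topology. In a fixed large
degree, the spaces of forms vanishing on these curves all have the same dimension, and any limit of
forms vanishing on $C_i$ vanishes on $C$. So $C_i\to C$ in the Grassmannian in which the Hilbert scheme
is embedded.
}
\end{rem}

\section{Scanning and negative tangents} \label{sec-scan}
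In this section $M=\PP^n$ with the Fubini-Study metric, $n\ge3$, and we abbreviate $\sE=\sE_{d,g}$ and
$\Gamma=\Gamma_{d,g}$. Choose a continuous function $\varepsilon\co\sE\to(0,\infty)$ such that
$\varepsilon(\Sigma)$ is less than the normal injectivity radius of $\Sigma$. Choose a continuous
function $\kappa\co[0,1)\to[1,\infty)$ which equals $1$ near $0$ and tends to $\infty$ at $1$. Suppose
that $x$ has distance $<\varepsilon(\Sigma)$ from $\Sigma$. Let $y=\exp_x(u)$ be the nearest point of
$\Sigma$, with $|u|$ equal to the distance, and let $\Pi\subset T_xM$ be the parallel transport of
$T_y\Sigma$ along this geodesic. Put
\[ \sigma_\Sigma(x)=\Pi+\kappa\big(|u|/\varepsilon(\Sigma)\big)\,u~\in~\sS(T_xM)~. \]
For all other $x$ put $\sigma_\Sigma(x)=\infty$. The scanning map is $\Sigma\mapsto\sigma_\Sigma$.
Since the metric is K\"ahler, it takes complex curves to sections of $\sS^\CC(TM)$.

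More generally one can scan with any tubular neighborhood of $\Sigma$ and any identification of the
tangent spaces of $M$ along its fibers. These choices form a contractible space. All of them, including
the ones in \cite{CRW}, give homotopic maps, and the equation $\sigma_\Sigma(x)=T_x\Sigma$ for
$x\in\Sigma$ holds throughout the homotopies.

For $V=T_xM$ let $N(V)\subset\sS(V)$ be the set of negative lines through the origin. It is a copy of
$\PP^{n-1}$, of codimension $4n-4$ in the $(6n-6)$-dimensional manifold $\sS(V)\smin\infty$. Let
$N\subset\sS(TM)$ be the union of the $N(T_xM)$.

\begin{lem} \label{lem-complex}
The inclusion $\Gamma^\CC_{d,g}\to\Gamma^\nr_{d,g}$ is a weak equivalence of path connected spaces.
\end{lem}

\proof Let $\textup{Gr}$ be the Grassmannian of oriented linear $2$-planes in $V$. The inclusion
$\PP(V)\to\textup{Gr}\smin N(V)$ is a homotopy equivalence. Indeed, lemma~\ref{lem-linear} shows that it
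is covered by a homotopy equivalence of frame bundles, and the inclusion of structure groups
$\CC^*\to GL_2^+(\RR)$ is a homotopy equivalence.

Cover $\sS(V)\smin N(V)$ by two open sets. The first consists of $\infty$ and the planes which miss the
origin. It is contractible, and so is its intersection with $\sS^\CC(V)$. The second consists of the
affine planes whose direction is not in $N(V)$. It is a vector bundle on $\textup{Gr}\smin N(V)$, and it
meets the first set in the complement of the zero section. Thus $\sS^\CC(V)\to\sS(V)\smin N(V)$ is an
equivalence over both open sets and over their intersection. It is therefore a weak equivalence, and so
is the induced map of section spaces.

Finally, $\sS(V)\smin N(V)\to\sS(V)$ is $(4n-5)$-connected and $4n-5>\dim M$. So it induces a bijection
on path components of section spaces. \qed

\medskip
Call $x\in M$ singular for $\sigma\in\Gamma$ if $\sigma(x)\in N$, and let no two distinct points be
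equivalent. This is a condition over $M$ on $\Gamma$, coherently open because $N$ is closed. For its
pullback to $\sE$, a point $x$ is singular for $\Sigma$ if and only if $x\in\Sigma$ and $T_x\Sigma$ is a
negative line. Hence
\[ \sE_M=\sE^\nr_{d,g}~,\qquad\Gamma_M=\Gamma^\nr_{d,g}~. \]

\begin{lem} \label{lem-scanlarge}
The conditions on $\sE$ and on $\Gamma$ are $(2n-4,q)$-large for every $q$.
\end{lem}

\proof A neighborhood of $\Sigma$ in $\sE$ is identified with an open set $O$ of smooth sections of the
normal bundle of $\Sigma$. The $1$-jets with a given value at a given point parametrize an open subset
of the Grassmannian of oriented planes. So the jets which define negative lines form a submanifold of
codimension $2n-2$ in the jet bundle. Suppose that $A$ interpolates $1$-jets at $q$ points, and let
$j\le q$. Then the elements of $O\cap A$ together with $j$ distinct points of $\Sigma$ where the jet is
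of this kind form a manifold of dimension $\dim A+2j-(2n-2)j$. This gives~(\ref{eqn-large}) for $\sE$.

For $\Gamma$ we use the fiberwise retraction $\Omega\to\sS(TM)$ of lemma~\ref{lem-thick}. Let $\Gamma'$
consist of the continuous sections of $\Omega$ which it carries into $\Gamma$. This is an open set in a
Banach space of sections of a vector bundle, and it retracts onto $\Gamma$. A point is singular for an
element of $\Gamma'$ if the value there lies in a certain submanifold of codimension $4n-4$. If $A$ is a
finite dimensional space of smooth sections which interpolates at $q$ points, then the elements of
$\Gamma'\cap A$ together with $j\le q$ distinct singular points form a manifold of dimension
$\dim A+2nj-(4n-4)j$. This gives~(\ref{eqn-large}) for $\Gamma'$. \qed

\medskip
Fix a finite set $T\subset M$. Let $\sX$ be $\sE$ or $\Gamma$. Evaluation of sections, preceded by
scanning in the first case, gives a map
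\[ \ev\co\sX\lra\prod_{x\in T}\sS(T_xM)~. \]
Put $N_T=\prod_{x\in T}N(T_xM)$ and $\sX^T=\ev^{-1}(N_T)$.

\begin{lem} \label{lem-thom}
The map $\sX^T\to N_T$ is a fiber bundle. There are isomorphisms
\[ H_i(D_T\sX)\cong H_{i-(4n-5)|T|}(\sX^T) \]
which commute with the scanning map.
\end{lem}

\proof A point $z=(\Pi_x+u_x)_{x\in T}$ near $N_T$, written with $u_x\perp\Pi_x$, describes a collection
of oriented tangent planes of $M$: the parallel transports of the $\Pi_x$ to the points $\exp_x(u_x)$.
For $z\in N_T$ and $z'$ close to $z$, choose a diffeomorphism $\phi_{z,z'}$ of $M$ which carries the
collection of $z$ to that of $z'$, depends continuously on $(z,z')$, and is the identity for $z=z'$.
For example, take a small euclidean motion in normal coordinates about each $x$ and cut it off with a
fixed bump function. These diffeomorphisms act on $\sE$. In the case of $\Gamma$, let $\phi_{z,z'}$
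instead be a fiber preserving homeomorphism of $\sS(TM)$, supported near $N_T$, which carries $z$ to
$z'$ and is constructed in the same way.

In both cases, if $s\in\sX^T$ and $\ev(s)=z$, then $\ev(\phi_{z,z'}s)=z'$ for all $z'$ sufficiently close
to $z$, locally uniformly in $s$. For $\sE$ this holds because $\kappa=1$ near $0$. If $z'\in N_T$, the
equation holds whenever $\phi_{z,z'}$ is defined, and this proves local triviality.

Let $\nu\to N_T$ be the normal bundle, identified with a tubular neighborhood. Letting $z'$ range over
the fiber $\nu_z$, we obtain a map $(s,z')\mapsto\phi_{z,z'}s$ from a neighborhood of the zero section
in $\ev^*\nu$ to $\sX$. Its inverse near $\sX^T$ takes $s'$ to $(\phi_{z,z'}^{-1}s',z')$, where
$z'=\ev(s')$ and $z$ is the projection of $z'$. Thus $\sX^T$ has arbitrarily small tubular neighborhoods
in $\sX$, with normal bundle $\ev^*\nu$. The bundle $\nu$ has rank $(4n-4)|T|$, and it is orientable
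because $N_T$ is simply connected.

Now $\sX_S$ is the intersection of the open sets $\sX_{\{x\}}$ for $x\in S$, and the union of the
$\sX_{\{x\}}$ for $x\in T$ is $\sX\smin\sX^T$. By Mayer-Vietoris and the Thom isomorphism,
\[ H_i(D_T\sX)\cong H_{i+|T|}(\sX,\sX\smin\sX^T)\cong H_{i+|T|-(4n-4)|T|}(\sX^T)~. \]
Both Thom classes are pulled back along $\ev$ from that of $\nu$. Scanning commutes with $\ev$ and maps
a small tubular neighborhood of $\sE^T$ into a given one of $\Gamma^T$. So the last statement follows
from the naturality of cap products. \qed

\proof[Proof of theorem~\ref{thm-scan}] We may assume $g\ge1$. By lemma~\ref{lem-pointed}, the map of
fiber bundles $\sE^T\to\Gamma^T$ over $N_T$ is homologically $r_2$-connected on each fiber. By the Serre
spectral sequence it is homologically $r_2$-connected. Lemma~\ref{lem-thom} shows that
$D_T\sE\to D_T\Gamma$ is homologically $(r_2+(4n-5)|T|)$-connected. Since $4n-5\ge2n=\dim M$, and in view
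of lemma~\ref{lem-scanlarge}, theorem~\ref{thm-compare} applies with $c=2n-4$, $r=r_2$ and $h=r_2+2$. \qed

\medskip
Together with theorem~\ref{thm-hilb} and lemma~\ref{lem-complex}, this proves theorem~\ref{thm-main}.

\section{Stable Betti numbers} \label{sec-betti}
Cohomology has real coefficients in this section. Let $Y=\sS^\CC(TM)$, a bundle on $M=\PP^n$ with fiber
$F=\sS^\CC(\CC^n)$. Put $K=H^*(M)=\RR[\xi]/\xi^{n+1}$. Let $\gamma$ be the tautological line bundle on
$\PP(TM)$ and $\gamma^\perp=TM/\gamma$. By the Thom isomorphism, $H^*(Y)$ is a free $K$-module on $1$ and
the classes $u\,c_1(\gamma)^j$ for $0\le j<n$, where $u$ is the Thom class of $\gamma^\perp$. So $F$ has
Poincar\'e polynomial $P(t^2)$. Put $v=u\,c_1(\gamma)$. If $\sigma$ is the scanning section of a curve in
$\sH_{d,g}$, then $\sigma^*u$ is Poincar\'e dual to the curve and $\gamma$ pulls back to its tangent
bundle. Therefore
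\begin{equation} \label{eqn-ab}
\sigma^*u=d\,\xi^{n-1}~,\qquad\sigma^*v=(2-2g)\,\xi^n~.
\end{equation}

\begin{lem} \label{lem-formal}
The algebra map $K\to H^*(Y)$, with zero differentials, is a model for $Y\to M$.
\end{lem}

\proof As a space over $M$, the fiberwise Thom space $Y$ is the homotopy pushout of
\[ M\longleftarrow\PP(\gamma^\perp)\lra\PP(\gamma^\perp\oplus\CC)~. \]
These are compact K\"ahler manifolds and holomorphic maps. By \cite{DGMS}, their de Rham algebras are
connected to their cohomology algebras by quasi-isomorphisms which are natural for holomorphic maps.
So the homotopy pullback of the cohomology algebras is a model for $Y$ over $K$. The right-hand arrow is
surjective in cohomology. Hence the homotopy pullback is equivalent to the strict pullback, which is
$H^*(Y)$. \qed

\medskip
Give classes of degree $2w$ the \emph{weight} $w$, and let $K\otimes\Lambda W\to H^*(Y)$ be the minimal
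bigraded model of the map in lemma~\ref{lem-formal}, constructed as in \cite{HS}. The space $W$ is graded
by weight $w$ and resolution degree $\delta\ge0$. The cohomological degree is $2w-\delta$, and the
differential preserves $w$ and lowers $\delta$ by $1$. As $H^*(Y)$ is free over $K$, reduction modulo
$\xi$ gives the minimal bigraded model $\Lambda W\to H^*(F)$. Taking Euler characteristics weight by
weight, we find
\begin{equation} \label{eqn-euler}
P(t)=\prod_{w\ge1}(1-t^w)^{-a_w}~,\qquad a_w=\sum_\delta(-1)^\delta\dim W_{w,\delta}~.
\end{equation}

The differential of $\Lambda W$ is decomposable, so induction on $\delta$ shows that
$w\ge(\delta+1)(n-1)$ for every generator. For $\delta=1$ we even have $w\ge2n-1$, because
$u^2=u\,c_{n-1}(\gamma^\perp)$ is nonzero in $H^*(F)$. Since $n\ge3$, it follows that the only generators
of degree $\le2n+1$ are two cocycles, of degrees $2n-2$ and $2n$. We can take them to be $u$ and $v$.

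We recall Haefliger's model for section spaces \cite{Hae}. Form the free graded commutative algebra on
symbols $y_j$ of degree $|y|-2j$, where $y$ runs through a basis of $W$ and $0\le j\le n$. Give it the
differential for which $y\mapsto\sum_j\xi^j\otimes y_j$ defines a map of differential $K$-algebras.
A model for the path component of a section $\sigma$ is the quotient by the differential ideal which
sets the generators of negative degree equal to zero, and those of degree zero equal to the numbers
prescribed by $\sigma^*$. In our case the generators of degree $\le0$ are the cocycles $u_n$, $u_{n-1}$
and $v_n$. For $(a,b)\in\RR^2$ let $\sM_{a,b}$ be obtained by setting
\[ u_n=0~,\qquad u_{n-1}=a~,\qquad v_n=b~. \]
Then by~(\ref{eqn-ab}),
\begin{equation} \label{eqn-model}
H^*(\Gamma^\CC_{d,g})\cong H^*(\sM_{d,2-2g})
\end{equation}
whenever $\sH_{d,g}$ is nonempty. The underlying graded algebra of $\sM_{a,b}$ is independent of $(a,b)$
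and finite dimensional in each degree. The differential is polynomial in $(a,b)$.

\proof[Proof of corollary~\ref{cor-betti}] The dimension of $H^i(\sM_{a,b})$ has a constant value $\beta_i$
outside the zero set of some nonzero polynomial $f_i(a,b)$. For all but finitely many $g$, the polynomial
$f_i(a,2-2g)$ in $a$ is nonzero, and so it does not vanish at large $d$. With~(\ref{eqn-model}) and
theorem~\ref{thm-main}, this proves the first statement.

Choose $(a,b)$ at which none of the $f_i$ vanishes. Give $y_j$ the weight of $y$ minus $j$. Since
$u_{n-1}$ and $v_n$ have weight zero, $\sM_{a,b}$ is graded by weight and its differential preserves the
weight. Its generators are exactly the $y_j$ of positive weight, and the degree of a homogeneous element
is at most twice its weight. Let $\chi_0(t)$ and $\chi_1(t)$ be the generating series, by weight, for the
dimensions of the even and the odd cohomology. Then
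\[ \chi(t):=\chi_0(t)-\chi_1(t)=\prod_{w\ge1}(1-t^w)^{-b_w}~,\qquad b_w=a_w+a_{w+1}+\dots+a_{w+n}~. \]

The product of the roots of $P$ has modulus $1$. If none of them were inside the unit circle, all would
be on it, and $P$ would be palindromic up to sign. For $n\ge3$ it is not. So $\rho<1$.

Write $A(t)=\sum a_wt^w$ and $B(t)=\sum_{w\ge1}b_wt^w$, and let $\theta(t)=1+t^{-1}+\dots+t^{-n}$. Then
$B-\theta A$ is a Laurent polynomial. By~(\ref{eqn-euler}) and M\"obius inversion,
\[ A(t)=\sum_{j\ge1}\frac{\mu(j)}{j}\log P(t^j)~,\qquad\log\chi(t)=\sum_{j\ge1}\frac{B(t^j)}{j}~. \]
So $A$, $B$ and $\chi$ converge for $|t|<\rho$, and in each of the two sums the terms with $j\ge2$ add up
to a holomorphic function on $|t|<\sqrt\rho$. Consequently
\[ \chi=\exp(\theta\log P+f)\qquad\textup{for }0<|t|<\rho~, \]
where $f$ is holomorphic on $0<|t|<\sqrt\rho$. As $P(\rho)>0$, the function $\chi$ continues analytically
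across $t=\rho$. It does not continue across a root $t_0$ of $P$ of modulus $\rho$. For otherwise the
equation
\[ \theta'\log P=\chi'/\chi-\theta P'/P-f' \]
would extend $\log P$ meromorphically across $t_0$, although its derivative has nonzero residue there.
Thus $\chi$ has radius of convergence exactly $\rho$.

Suppose that one of $\chi_0$, $\chi_1$ had a larger radius. Then the other would be a series with
nonnegative coefficients and radius $\rho$ which is regular at $\rho$. This contradicts Pringsheim's
theorem. So both radii are $\le\rho$. Since degrees are at most twice weights, we have for $0<z<1$
\[ \sum_{i\textup{ even}}\beta_iz^i\ge\chi_0(z^2)~,\qquad\sum_{i\textup{ odd}}\beta_iz^i\ge\chi_1(z^2)~. \]
Hence both sums on the left diverge for $z>\sqrt\rho$. \qed

\begin{expl} {\rm
Let $n=3$. In degrees $\le10$ the space $W$ is spanned by $u$, $v$ and an element $y$ of degree $9$ whose
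differential is $uv$ modulo $\xi$. So the generators of $\sM_{a,b}$ of degree $\le4$ are $u_1,v_2$ in
degree $2$, then $y_3$ in degree $3$, and $u_0,v_1$ in degree $4$. The differential of $y_3$ contains the
term $u_1v_2$. The stable Betti numbers of the Hilbert scheme of smooth space curves therefore begin
with $1,0,2,0,4$.
}
\end{expl}

\appendix
\section{Sheaves of chains and duality} \label{sec-sheaves}
Our reference for sheaf theory is \cite{Bre}. We use sheaves only on locally compact separable metric
spaces of finite dimension. Cohomological dimension is bounded by covering dimension, and covering
dimension by Hausdorff dimension \cite[Ch.~VII]{HW}. So $R\Gamma_c$ is defined on unbounded complexes, it
respects stalkwise quasi-isomorphisms, and it commutes with directed colimits. The stalks of derived
direct images with proper support are the compactly supported cohomology groups of the fibers.

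\begin{lem} \label{lem-supp}
Let $\sG$ be a sheaf on a locally compact set $B\subset\RR^N$ whose stalks vanish outside a set $Z$, not
necessarily closed. Then $H^a_c(B;\sG)=0$ for $a>\dim Z$.
\end{lem}

\proof The sheaf $\sG$ is the directed union of subsheaves generated by finitely many local sections.
Each of these has a finite filtration whose quotients are generated by one local section, and the stalks
of the quotients vanish outside $Z$. So we may assume that $\sG$ is generated by one section over an open
set. The set $Z'\subset Z$ where this section is nonzero is locally closed, and $\sG$ is the extension by
zero of a sheaf on $Z'$. Hence $H^a_c(B;\sG)=H^a_c(Z';\sG)$, which vanishes for $a>\dim Z'$. \qed

\medskip
Let $Q$ be a compact metric space of finite dimension, $\sX$ any space and $\sU\subset\sX\times Q$ an open
set, with slices $\sU_w\subset\sX$. For a singular simplex $f\co\Delta^i\to\sX$, the set $O_f$ of all
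$w\in Q$ with $f(\Delta^i)\subset\sU_w$ is open. Let $\sC_\sU$ be the complex of sheaves on $Q$ which in
homological degree $i$ is $\bigoplus_f\ZZ_{O_f}$, where $\ZZ_{O_f}$ is the extension by zero. It is a
subcomplex of the constant complex $C_*(\sX)$, and its stalk at $w$ is $C_*(\sU_w)$.

\begin{lem} \label{lem-dual}
If $\sX$ is open in $\RR^N$, there is a chain of quasi-isomorphisms
\[ R\Gamma(Q;\sC_\sU)\simeq R\Gamma_c(\sU;\ZZ)[N]~, \]
natural for inclusions of open sets $\sU$.
\end{lem}

\proof For open $O\subset Q$ let $\sU(O)=\{s~|~\{s\}\times\bar O\subset\sU\}$. This is open in $\RR^N$,
and $\sU_w$ is the directed union of the $\sU(O)$ with $w\in O$. So $\sC_\sU$ is the sheafification of
$O\mapsto C_*(\sU(O))$. Let $\sL$ be a bounded soft resolution of $\ZZ$ on $\RR^N$. Poincar\'e duality
gives a chain of quasi-isomorphisms between $C_*(U)$ and $\Gamma_c(U;\sL)[N]$, natural for inclusions of
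open sets $U\subset\RR^N$. So we may replace $\sC_\sU$ by the sheafification of
$O\mapsto\Gamma_c(\sU(O);\sL)[N]$.

Pulling back sections defines a map from this presheaf to $(\pr_2)_!\,\pr_1^*\sL[N]$, where $\pr_1$ and
$\pr_2$ are the projections of $\sU$. The map is bijective on stalks, both stalks at $w$ being
$\Gamma_c(\sU_w;\sL)[N]$. As $\pr_1^*\sL$ is a resolution of $\ZZ$ which is soft on the fibers of $\pr_2$,
the target represents $R(\pr_2)_!\ZZ[N]$. Now apply $R\Gamma(Q;-)$. \qed

\section{Thickenings and boundary conditions} \label{sec-bdry}
We use the notation of section~\ref{sec-scan}.

\begin{lem} \label{lem-thick}
There are a fiberwise embedding of $\sS(TM)$ in a vector bundle on $M$, an open neighborhood $\Omega$ of
its image, and a fiberwise retraction $R\co\Omega\to\sS(TM)$ such that $R^{-1}(N)$ is a smooth submanifold
of codimension $4n-4$.
\end{lem}

\proof Embed $\sS(TM)$ in $\Lambda^2_\RR TM\oplus TM$ by
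\[ \Pi+u\mapsto(\omega_\Pi,u)/(1+|u|^2)~,\qquad\infty\mapsto0~, \]
where $u\perp\Pi$ and $\omega_\Pi$ is the unit bivector of $\Pi$. This is a smooth embedding away from
$\infty$. The fibers are compact semi-algebraic sets, hence euclidean neighborhood retracts. So there is
a fiberwise retraction $R_0$ of a neighborhood onto $\sS(TM)$; see \cite[\S1]{Dol}. Near $N$ we also have
the fiberwise nearest point projection $R_1$, which is a smooth submersion onto the manifold part of
$\sS(TM)$. Let $\psi$ be a cutoff function supported in the domain of $R_1$ and equal to $1$ on an open
neighborhood $C$ of $N$. Then
\[ R(z)=R_0\big(\psi(z)R_1(z)+(1-\psi(z))z\big) \]
defines a fiberwise retraction on a neighborhood of $\sS(TM)$, and $R=R_1$ on $C$. The set
$R^{-1}(N)\smin C$ is closed in that neighborhood and disjoint from $\sS(TM)$. Deleting it, we obtain
$\Omega$. \qed

\medskip
The relative form of theorem~\ref{thm-crw} is as follows.

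\begin{thm} \label{thm-crwrel} \cite[Thms.~1.1 and~1.4]{CRW}
Let $M'$ be a compact simply connected manifold of dimension $\ge5$, and fix a collection of disjoint
oriented circles in $\partial M'$, possibly empty. Let $g\ge1$. Consider the space of connected oriented
collared surfaces of genus $g$ in $M'$ with this boundary, and its scanning map to the space of sections
of $\sS(TM')$ with the corresponding fixed boundary values. As a map to the union of the path components
which it meets, it induces an isomorphism in integral homology in degrees $\le(2g-2)/3$.
\end{thm}

Let $T\subset M$ be finite and let $\Pi=(\Pi_x)_{x\in T}$ be a collection of oriented linear planes
$\Pi_x\subset T_xM$. Let $\sE(\Pi)\subset\sE$ consist of the surfaces which contain $T$ and have these
tangent planes. Let $\Gamma(\Pi)\subset\Gamma$ consist of the sections with these values. In both cases
this is the fiber of $\ev$ over $\Pi$.

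\begin{lem} \label{lem-pointed}
For $g\ge1$, the scanning map $\sE(\Pi)\to\Gamma(\Pi)$ is homologically $r_2$-connected.
\end{lem}

\proof Choose disjoint closed geodesic balls $B_x$ about the points of $T$, and let $M'$ be the complement
of their interiors. It is simply connected. The disks $\Delta_x\subset B_x$ obtained by exponentiating
$\Pi_x$ determine circles in $\partial M'$. For the moment we allow all degrees and all path components.

Gluing in the disks identifies the space of surfaces in theorem~\ref{thm-crwrel} with the space of closed
surfaces of genus $g$ which meet each $B_x$ in $\Delta_x$. Its inclusion in the space of surfaces through
$T$ with tangent planes $\Pi$ is a weak equivalence. Indeed, in a small enough ball about $x$, the members
of a compact family are graphs over $\Delta_x$ of functions with vanishing $1$-jet at $x$. We cut these
functions off near $x$ by a linear homotopy. Then we apply a radial isotopy of $M$ which expands the
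region where the graphs are flat until it contains $B_x$. Surfaces which already meet $B_x$ in $\Delta_x$
retain this property during both steps.

Similarly, extension by the scanning sections of the disks maps the section space in
theorem~\ref{thm-crwrel} to the space of sections on $M$ with values $\Pi$ on $T$. This is a weak
equivalence because $B_x$ contracts to $x$. The two equivalences commute with scanning if the tubular
neighborhoods are taken to be standard on the $B_x$ and cylindrical near $\partial M'$. As noted in
section~\ref{sec-scan}, changing these choices alters the scanning map by a homotopy which fixes the
values on $T$.

It remains to select components. The space $\Gamma(\Pi)$ is path connected, being the fiber of a
fibration from the path connected space $\Gamma$ to the simply connected space $\prod_x\sS(T_xM)$.
The degree of a surface can be read off from its scanning section by pulling back the Thom class. Hence
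the preimage of $\Gamma(\Pi)$ is exactly $\sE(\Pi)$, which is nonempty. The lemma now follows from
theorem~\ref{thm-crwrel}. \qed

\end{document}
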